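\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\hf}{\tfrac{1}{2}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\GR}{\Gamma_{\mathbb{R}}}

\begin{document}
\title{Almost All Short Intervals Contain Simple Zeroes\\ of the Riemann Zeta-Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At height $T$ the zeroes of the Riemann zeta-function are on average $2\pi/\log T$ apart. Selberg proved that if $h\log T\to\infty$ then almost every interval of length $h$ on the critical line contains a zero. Simple zeroes have been guaranteed only in intervals longer than $T^{0.55}$. This paper shows, unconditionally, that as soon as $h\log T\to\infty$ a positive proportion of the zeroes in almost every interval are simple and on the critical line. It also shows that the $k$th moment of the gaps between zeroes on the critical line has the expected order for $1\leq k<3$, which settles the order of their mean square.
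\end{abstract}

\section{Zeroes in Short Intervals}

Write $L=\log T$ and $\GR(s)=\pi^{-s/2}\Gamma(s/2)$, and let $\theta(t)$ be the continuous argument of $\GR(\hf+it)$. Hardy's function $Z(t)=e^{i\theta(t)}\zeta(\hf+it)$ is real, and its real zeroes give the \textbf{critical zeroes} of $\zeta(s)$. The number of all non-trivial zeroes up to height $t$ is
\begin{equation}\label{RvM}
N(t)=\pi^{-1}\theta(t)+1+S(t),\qquad S(t)=\pi^{-1}\arg\zeta(\hf+it).
\end{equation}
Fujii \cite{Fujii} (see also \cite[\S9.25]{Titchmarsh}) proved that
\begin{equation}\label{Fuj}
\int_{T}^{2T}|S(t+h)-S(t)|^{2}\,dt\ll T\log(3+hL)\qquad(0\leq h\leq\hf T).
\end{equation}
So if $hL\to\infty$ then $N(t+h)-N(t)\sim hL/2\pi$ for \textbf{almost all} $t$, that is, for all $t\in[T,2T]$ outside a set of measure $o(T)$.

This says nothing about real parts or multiplicities. Selberg \cite{Selberg} showed that almost all of these intervals contain a critical zero of odd order, and Karatsuba \cite{Karatsuba} gave lower bounds for the number of such zeroes in almost all short intervals. Their method detects changes of sign, so it cannot tell a simple zero from a triple one.

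Simple zeroes were first detected by Levinson's method \cite{Levinson,HB}. Alp\"oge and Furman \cite{AF} have now shown that more than two thirds of all zeroes are simple and critical, and Lamzouri \cite{Lamzouri} has given a second proof. These global results allow a positive proportion of short intervals to contain no simple zero. Steuding \cite{Steuding} found a positive proportion of simple critical zeroes in every interval of length $T^{0.552}$, and Wang \cite{Wang} lowered the exponent to any number above $0.5501\ldots$. No shorter length appears to have been known even for almost all intervals.

In \S\ref{simple} the length is reduced, for almost all intervals, to any $h$ with $hL\to\infty$. In \S\ref{gaps} the exceptional set in Selberg's theorem is reduced far enough to give the mean square of the gaps between critical zeroes. In both sections a fourth moment controls the set on which a second moment argument fails.

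\subsection{Mean values}

For a fixed smooth $\Phi\geq0$, not identically zero and compactly supported in $(0,\infty)$, put
\[
\av{G}=\int\Phi(t/T)G(t)\,dt\Big/\int\Phi(t/T)\,dt .
\]
Since $\Phi$ is arbitrary, upper bounds for such averages of non-negative functions apply on any range $t\asymp T$.

The following formula is quoted. For $k=2$ it is Theorem 1.1 of Bettin, Bui, Li and Radziwi\l\l\ \cite{BBLR}, which extends work of Hughes and Young \cite{HY}. For $k=1$ it is classical, and follows from \cite[Lemma 5]{Young} on moving the line of integration in the weight there.

\begin{lem}\label{twist}
Let $k\in\{1,2\}$ and fix $\vartheta<1/4$. Let $u_{n},v_{n}\ll_{\epsilon}n^{\epsilon}$ be supported on $n\leq T^{\vartheta}$, and let $\cA=(\alpha_{j})$, $\cB=(\beta_{j})$ be lists of $k$ complex numbers, each $O(1/L)$. Let $\cZ(\cA,\cB)$ be the meromorphic continuation of
\[
\sum_{ml_{1}\cdots l_{k}=nl_{1}'\cdots l_{k}'}\frac{u_{m}v_{n}}{\sqrt{mn}}\prod_{j}l_{j}^{-1/2-\alpha_{j}}(l_{j}')^{-1/2-\beta_{j}} .
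\]
Then, for some $c>0$,
\begin{multline*}
\av{\prod_{j}\zeta(\hf+\alpha_{j}+it)\zeta(\hf+\beta_{j}-it)\sum_{m,n}\frac{u_{m}v_{n}}{\sqrt{mn}}\Big(\frac{m}{n}\Big)^{-it}}\\
=\sum_{\substack{\cA'\subset\cA,\ \cB'\subset\cB\\|\cA'|=|\cB'|}}\av{\Big(\frac{t}{2\pi}\Big)^{-\sum\cA'-\sum\cB'}}\cZ(\cA^{*},\cB^{*})+O(T^{-c}),
\end{multline*}
where $\cA^{*}=(\cA\setminus\cA')\cup(-\cB')$ and $\cB^{*}=(\cB\setminus\cB')\cup(-\cA')$.
\end{lem}

For real $e$ let $d_{e}(n)$ be the Dirichlet coefficients of $\zeta(s)^{e}$. Fix real numbers $e_{i},e_{j}'$. For $\Re x_{i},\Re y_{j}>0$,
\begin{equation}\label{euler}
\sum_{\prod m_{i}=\prod n_{j}}\prod_{i}\frac{d_{e_{i}}(m_{i})}{m_{i}^{1/2+x_{i}}}\prod_{j}\frac{d_{e_{j}'}(n_{j})}{n_{j}^{1/2+y_{j}}}
=E(x,y)\prod_{i,j}\zeta(1+x_{i}+y_{j})^{e_{i}e_{j}'},
\end{equation}
where $E$ is holomorphic and bounded for $\Re x_{i},\Re y_{j}\geq-1/8$. Indeed the Euler factor on the left is $1+\sum e_{i}e_{j}'p^{-1-x_{i}-y_{j}}+O(p^{-3/2})$ in that region. If $\sum e_{i}=0$ then each Euler factor equals $1$ at $x=y=0$, so $E(0,0)=1$.

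The zeta factors are estimated as follows. Suppose that $\Re z\ll1$ and $|z|\geq1$, and that either $\Re z\geq1$ or $|\Im z|\leq T$. Then
\begin{equation}\label{size}
\log|\zeta(1+z/L)|=\Re\sum_{p\leq T}p^{-1-i\Im z/L}+O(1).
\end{equation}
For $\Re z\geq1$ this follows from the Euler product and Mertens' theorems. In the other case, integrate $\zeta'/\zeta(s)=-(s-1)^{-1}+O(L)$ horizontally \cite[Theorems 3.11 and 5.17]{Titchmarsh}. Mertens' theorems also give
\begin{equation}\label{move}
\sum_{p\leq T}p^{-1}|1-p^{i\xi/L}|\ll\log(2+|\xi|)\qquad(\xi\in\mathbb{R}).
\end{equation}
In particular the left side of (\ref{size}) is $\log L+O(\log(2+|z|))$.

Finally, let $g$ be smooth on $[0,\infty)$ with bounded support, and let $\nu>0$. Extending $e^{\nu x}g(x)$ to a smooth function of compact support on $\mathbb{R}$ gives
\begin{equation}\label{four}
g\Big(\frac{\log n}{L}\Big)=\int_{\mathbb{R}}\widehat{g}(\xi)\,n^{-(\nu+i\xi)/L}\,d\xi\qquad(n\geq1),
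\end{equation}
with $\widehat{g}$ rapidly decreasing. This way of treating smooth cut-offs is familiar from sieve theory \cite[Appendix D]{GT}.

\section{Simple Zeroes}\label{simple}

Levinson's method, in the form given by Conrey \cite{Conrey}, depends on a polynomial $Q$. Heath-Brown \cite{HB} and Selberg observed that it counts simple zeroes when $Q$ is linear. Conrey, Farmer, Kwan, Lin and Turnage-Butterbaugh \cite{CFKLT} showed that a $Q$ resembling a step function yields a positive proportion of critical zeroes however short the mollifier. This section uses both observations to find simple zeroes in almost all short intervals (\textbf{Theorem \ref{t1}} on p.\pageref{t1}).

\subsection{Outline}

The method needs the mean square of a mollified function. To obtain it on almost every interval of length $K/L$, with $K$ a large constant, the variance of the local mean square will be computed. This is a fourth moment, and \textbf{Lemma \ref{twist}} restricts the mollifier to length below $T^{1/8}$.

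With so short a mollifier the linear $Q$ gives a negative lower bound, about $-7.4\%$. However, that bound counts a triple zero with weight $-1$. A step-like $Q$ gives about $+8.1\%$ and counts a triple zero with weight $+1$. In the sum of the two counts only simple zeroes have positive weight.\footnote{Inequalities with different weights on the multiplicities were combined by Farmer \cite{Farmer} to count distinct zeroes.}

\subsection{Two ways of counting}

Call a real polynomial $Q(x)=\sum Q_{j}x^{j}$ \textbf{admissible} if $Q(0)=1$ and $Q(x)+Q(1-x)$ is a non-zero constant. Put $\Psi=\GR\zeta$, and define $V$ and $V_{0}$ by
\[
\GR(s)V(s)=Q\Big(\frac12-\frac1L\frac{d}{ds}\Big)\Psi(s),\qquad V_{0}(s)=Q\Big(-\frac1L\frac{d}{ds}\Big)\zeta(s).
\]
For $s=\sigma+it$ with $0\leq\sigma\leq4$ and $t\asymp T$, Stirling's formula shows that $\GR'/\GR-L/2$ and its derivatives are $O(1)$. Hence
\begin{equation}\label{V0}
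V(s)=V_{0}(s)+O\Big(L^{-1}\sum_{j\leq\deg Q}L^{-j}|\zeta^{(j)}(s)|\Big).
\end{equation}
The polynomial $Q(\hf-y)-Q(\hf)$ is odd. On the critical line $\Psi$ is real and its odd derivatives are purely imaginary, so there
\begin{equation}\label{real}
\Re(\GR V)=Q(\hf)\Psi .
\end{equation}

Let $t'=t+K/L$, where neither $t$ nor $t'$ is the ordinate of a zero of $V\zeta$. Let $\pi\Delta$ be the change in $\arg\GR V$ from $\hf+it$ to $\hf+it'$, along the critical line indented to the left of any zeroes of $V$. Let $N_{V}$ be the number of zeroes of $V$ with $\hf\leq\sigma\leq2$ and ordinate in $(t,t')$. Arguments are continued horizontally from $\sigma=2$, where $V=\zeta+O(1/L)$ has positive real part. The argument principle and (\ref{RvM}) give
\begin{equation}\label{Delta}
\Delta=N(t')-N(t)-2N_{V}+\frac1\pi\Big[\arg V(\hf+iu)-\arg\zeta(\hf+iu)\Big]_{u=t}^{u=t'} .
\end{equation}

\begin{lem}\label{count}
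Let $n_{m}$ be the number of distinct critical zeroes of multiplicity $m$ with ordinate in $(t,t')$. For every admissible $Q$,
\[
\sum_{m\ \mathrm{odd}}n_{m}\geq\Delta-1 .
\]
If $Q$ has degree one then also $\sum_{m}(2-m)n_{m}\geq\Delta-1$.
\end{lem}

To see this, write $(\GR V)(\hf+iu)=U(u)\prod_{j}(u-u_{j})^{k_{j}}$, where the $u_{j}$ lie in $(t,t')$ and $U$ does not vanish there. Each indentation contributes $-\pi k_{j}$, so $\arg U$ changes by $\pi(\Delta+\sum k_{j})$. Therefore $\Re U$ changes sign at least $\Delta+\sum k_{j}-1$ times. By (\ref{real}) each of these changes, unless it occurs at some $u_{j}$, is a sign change of $\Psi$. This gives the first inequality.

If $Q$ has degree one, the real and imaginary parts of $\GR V$ are non-zero multiples of $\Psi(\hf+iu)$ and of its $u$-derivative. The $u_{j}$ are then exactly the multiple critical zeroes, and $\sum k_{j}=\sum(m-1)n_{m}$. Moreover $\Re U$ has exactly $\sum n_{m}$ zeroes. The second inequality follows.

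\subsection{The local mean square}

Let $g$ be real and smooth on $[0,\infty)$, with compact support in $[0,1/8)$ and $g(0)=1$. Put $I_{0}=\int_{0}^{\infty}g^{2}$ and $I_{1}=\int_{0}^{\infty}(g')^{2}$, and for complex $a,b$ let
\[
G_{a,b}(t)=\zeta\Big(\frac12+\frac aL+it\Big)\zeta\Big(\frac12+\frac bL-it\Big)\bigg|\sum_{n}\frac{\mu(n)}{n^{1/2+it}}\,g\Big(\frac{\log n}{L}\Big)\bigg|^{2}.
\]

\begin{lem}\label{decor}
As $T\to\infty$, locally uniformly in $a,b,a',b'\in\mathbb{C}$ and $v\in\mathbb{R}$,
\begin{gather*}
\av{G_{a,b}}\to m(a,b)=\frac{1+e^{-a-b}}{2}+(I_{1}+abI_{0})\int_{0}^{1}e^{-(a+b)x}\,dx,\\
\av{G_{a,b}(t)G_{a',b'}(t+v/L)}\to m_{v}(a,b,a',b')
\end{gather*}
for some function $m_{v}$. As $|v|\to\infty$, $m_{v}\to m(a,b)m(a',b')$ locally uniformly.
\end{lem}

The first limit is the usual one in Levinson's method \cite{Conrey,Young}, and the two may be derived together. Apply \textbf{Lemma \ref{twist}} with shifts $\cA/L$ and $\cB/L$, where
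\[
\cA=(a),\ \cB=(b)\qquad\text{or}\qquad\cA=(a,a'+iv),\ \cB=(b,b'-iv).
\]
The Dirichlet polynomials have length at most $T^{\vartheta}$ for some $\vartheta<1/4$.

The averages are entire in $a,b,a',b'$. By Cauchy's formula it is enough to work on the torus $|a|=r$, $|b|=2r$, $|a'|=3r$, $|b'|=4r$, with $r$ fixed and large. If $|v|\leq r-1$ or $|v|\geq8r$, then every sum $\alpha+\beta$ with $\alpha\in\cA^{*}$ and $\beta\in\cB^{*}$ has modulus at least $1$.

Insert (\ref{four}) with $\nu=4r+1$, writing $z,w,z',w'$ for the variables $\nu+i\xi$. Put
\[
\mathcal{U}=(z),\ \mathcal{W}=(w)\qquad\text{or}\qquad\mathcal{U}=(z,z'+iv),\ \mathcal{W}=(w,w'-iv).
\]
Now use (\ref{euler}) with exponents $\pm1$, continued analytically in the shifts. There are as many zeta factors in the numerator as in the denominator, and $E(0,0)=1$. By (\ref{size}) and (\ref{move}) the product is bounded by a polynomial in the $\xi$'s. Dominated convergence shows that $\cZ(\cA^{*}/L,\cB^{*}/L)$ tends to the integral, against the factors $\widehat{g}(\xi)$, of
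\begin{equation}\label{ratio}
\frac{\prod_{\alpha\in\cA^{*},\,y\in\mathcal{W}}(\alpha+y)\prod_{\beta\in\cB^{*},\,x\in\mathcal{U}}(\beta+x)}{\prod_{\alpha\in\cA^{*},\,\beta\in\cB^{*}}(\alpha+\beta)\prod_{x\in\mathcal{U},\,y\in\mathcal{W}}(x+y)} .
\end{equation}
The factor multiplying it tends to $\exp(-\sum\cA'-\sum\cB')$.

For $k=1$ write $(z+w)^{-1}=\int_{0}^{\infty}e^{-(z+w)x}dx$. The sum of the two terms becomes
\[
\frac{1}{a+b}\int_{0}^{\infty}\left\{(ag-g')(bg-g')-e^{-a-b}(ag+g')(bg+g')\right\}dx .
\]
This equals $m(a,b)$, since $\int gg'=-\hf$.

For $k=2$ there are six terms. In four of them $a$ is exchanged with $b$ or not at all, and likewise $a'+iv$ with $b'-iv$. In these terms, the factors of (\ref{ratio}) that are free of $v$ form a product of two terms from the case $k=1$. Each remaining factor is $\pm iv+O(1)$ for fixed $\xi$'s. There are four of them in the numerator and four in the denominator, with two of each sign in both places. Their quotient therefore tends to $1$.

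In the other two terms (\ref{ratio}) has four large factors in the numerator and six in the denominator, so it tends to $0$. For example, exchanging $a$ with $b'-iv$ gives $\cA^{*}=(-b'+iv,a'+iv)$ and $\cB^{*}=(b,-a)$.

Since $|2\nu+i(\xi\pm v)|\gg|v|/(1+|\xi|)$, all six expressions are bounded by a polynomial in the $\xi$'s, uniformly for $|v|\geq8r$. Dominated convergence now completes the proof of \textbf{Lemma \ref{decor}}. The proof is unchanged, and uniform in $x$, if $g(y)$ is replaced by $e^{-xy}g(y)$ with $x$ real and bounded.

Fix $R\geq1$, and suppose from now on that $g(y)=e^{Ry}$ on some interval $[0,\eta]$ with $\eta>0$. Put $\sigma_{0}=\hf-R/L$ and
\[
M(s)=\sum_{n}\frac{\mu(n)}{n^{s+R/L}}\,g\Big(\frac{\log n}{L}\Big),\qquad F=VM,\qquad F_{j}=(-L)^{-j}\zeta^{(j)}M .
\]
The coefficients of $M$ equal $\mu(n)$ for $n\leq T^{\eta}$. Differentiating the first limit in \textbf{Lemma \ref{decor}} gives, for fixed $B$ and $j$,
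\begin{equation}\label{bdd}
\av{|F_{j}(\hf+x/L+it)|^{2}}\ll1\qquad(|x|\leq B).
\end{equation}
By (\ref{V0}) the same bound holds for $F$.

The function $|V_{0}M(\sigma_{0}+it)|^{2}$ is obtained by applying $Q(-\partial_{a})Q(-\partial_{b})$ to $G_{a,b}(t)$ at $a=b=-R$. With $\omega(x)=e^{Rx}Q(x)$, its mean therefore tends to
\begin{equation}\label{c}
c=\frac{\omega(0)^{2}+\omega(1)^{2}}{2}+I_{1}\int_{0}^{1}\omega^{2}+I_{0}\int_{0}^{1}(\omega')^{2}.
\end{equation}
Its correlation at distance $v/L$ tends to a bounded function $C(v)$, and $C(v)\to c^{2}$ as $|v|\to\infty$. Hence its average over $[t,t+K/L]$ has limiting variance
\[
K^{-2}\int_{0}^{K}\!\!\int_{0}^{K}\{C(v-v')-c^{2}\}\,dv\,dv',
\]
which tends to $0$ as $K\to\infty$. By (\ref{V0}) and (\ref{bdd}), $F-V_{0}M$ has mean square $O(L^{-2})$ on the line $\sigma=\sigma_{0}$. So, given $\epsilon>0$, if $K$ is sufficiently large and then $T$ is sufficiently large,
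\begin{equation}\label{local}
\frac1K\int_{0}^{K}|F(\sigma_{0}+it+iv/L)|^{2}\,dv\leq c+\epsilon
\end{equation}
for all $t\in[T,3T]$ outside a set of measure $\epsilon T$.

\subsection{The other three sides}

To apply Littlewood's lemma on so small a rectangle, $F$ must also be controlled on the right and along the two horizontal edges.

\begin{lem}\label{sides}
Fix $0<\epsilon\leq\hf$, $B\geq2$ and $K\geq0$, and let $T$ be large.

\emph{(i)} For $t\in[T,4T]$ outside a set of measure $O(T\epsilon^{-2}(B^{-2}+KB^{-3}))$, the inequality $|F(s)-1|\leq\epsilon$ holds throughout
\[
\hf+B/L\leq\sigma\leq2,\qquad t\leq\Im s\leq t+K/L .
\]
The implied constant is independent of $\epsilon$, $B$ and $K$.

\emph{(ii)} There is a constant $C_{\epsilon}$ such that, for $t\in[T,4T]$ outside a set of measure $\epsilon T$, $|\arg F(\sigma+it)|\leq C_{\epsilon}$ for $\sigma_{0}\leq\sigma\leq2$.
\end{lem}

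The first step is to show that
\begin{equation}\label{decay}
\av{|F(\hf+x/L+it)-1|^{2}}\ll x^{-2}\qquad(1\leq x\leq5L/2).
\end{equation}
Define $\Lambda_{j}$ by $(-1)^{j}\zeta^{(j)}/\zeta=\sum\Lambda_{j}(n)n^{-s}$, so that $0\leq\Lambda_{j}(n)\leq\log^{j}n$. Write
\[
F_{j}=D_{j}+E_{j},\qquad D_{j}(s)=L^{-j}\sum_{n\leq T^{\eta}}\Lambda_{j}(n)n^{-s}.
\]
Then $D_{0}=1$. For $j\geq1$, use $\log^{j}n\ll(L/x)^{j}n^{x/L}$ and the mean value theorem for Dirichlet polynomials. On the line $\sigma=\hf+x/L$ these give
\[
\av{|D_{j}|^{2}}\ll L^{-2j}(L/x)^{j}\sum_{n}\Lambda_{j}(n)n^{-1-x/L}\ll x^{-2j}.
\]

By (\ref{bdd}), $E_{j}$ has bounded mean square when $x=1$. Its Dirichlet series is supported on $n>T^{\eta}$, so $E_{j}\ll T^{-\eta}$ on $\sigma=3$. The convexity of mean values \cite[\S7.8]{Titchmarsh} now gives\footnote{To localise, apply convexity to $E_{j}(s)\{(s-1)/(s+1)\}^{j+1}e^{(s-i\tau)^{2}}$, and then integrate over $\tau\asymp T$ using H\"older's inequality.} $\av{|E_{j}|^{2}}\ll e^{-\eta x/3}$ between these lines. Since $V_{0}M=\sum Q_{j}F_{j}$ and $Q_{0}=1$, the bound (\ref{decay}) follows from (\ref{V0}).

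For (i), take a point $s$ of the region and use the subharmonicity of $|F-1|^{2}$ on the disc about $s$ of radius $\hf(\sigma-\hf)$. This gives
\[
|F(s)-1|^{2}\ll\int_{B/2}^{5L/2}\int_{|v|\leq K+x}\Big|F\Big(\frac12+\frac{x+iv}{L}+it\Big)-1\Big|^{2}\,\frac{dv\,dx}{x^{2}} .
\]
The right side does not depend on $s$, and by (\ref{decay}) its mean is $O(B^{-2}+KB^{-3})$. Part (i) follows from Markov's inequality.

For (ii), use (i) with $K=0$ to choose $B=B(\epsilon)$ such that $|F(\sigma+it)-1|\leq\hf$ for $\hf+B/L\leq\sigma\leq2$, outside a set of measure $\epsilon T/2$. Consider the disc with centre $\hf+B/L+it$ and radius $2(B+R)/L$. By (\ref{bdd}) and subharmonicity, the maximum of $|F|^{2}$ on this disc has mean $O_{\epsilon}(1)$. It is therefore $O_{\epsilon}(1)$ outside another set of measure $\epsilon T/2$.

Apply Jensen's formula to $F(z+it)+\overline{F(\bar z+it)}$, as in \cite[\S9.4]{Titchmarsh}. It shows that $\Re F(\sigma+it)$ has $O_{\epsilon}(1)$ zeroes for $\sigma_{0}\leq\sigma\leq\hf+B/L$. This bounds the argument, and \textbf{Lemma \ref{sides}} is proved.

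\medskip
Now fix a small $\epsilon>0$, take $K$ large in terms of $\epsilon$, and let $T$ be large. For all $t\in[T,3T]$ outside a set of measure $O(\epsilon T)$, the following hold together:
\begin{itemize}
\item the bound (\ref{local});
\item part (i) of \textbf{Lemma \ref{sides}} with $B=\sqrt{K}$;
\item part (ii) at both $t$ and $t'$, for $F$ and also for $\zeta M$ (the case $Q=1$);
\item $N(t')-N(t)\geq(1-\epsilon)K/2\pi$, by (\ref{RvM}) and (\ref{Fuj}).
\end{itemize}
For such $t$, every zero counted by $N_{V}$ is a zero of $F$ in the rectangle
\[
\sigma_{0}\leq\sigma\leq\hf+\sqrt{K}/L,\qquad t\leq\Im s\leq t',
\]
at distance at least $R/L$ from its left edge. Littlewood's lemma \cite[\S9.9]{Titchmarsh} and the concavity of the logarithm give
\[
2\pi RN_{V}\leq\hf K\log(c+\epsilon)+2\epsilon K+2C_{\epsilon}(\sqrt{K}+R).
\]
The last term of (\ref{Delta}) is $O_{\epsilon}(1)$, because $\arg V-\arg\zeta=\arg F-\arg\zeta M+O(1)$. Thus
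\[
\Delta\geq\frac{K}{2\pi}\Big(1-\frac{\log c}{R}-O(\epsilon)\Big).
\]
As $\epsilon$ is arbitrary, this proves the next lemma.

\begin{lem}\label{lev}
Let $\kappa<1-R^{-1}\log c$ and $\epsilon>0$. For every sufficiently large $K$, and all $T\geq T_{0}(K)$, the inequality $\Delta\geq\kappa K/2\pi$ holds for all $t\in[T,3T]$ outside a set of measure $\epsilon T$.
\end{lem}

\subsection{The choice of parameters}

The functions $g$ allowed above approximate $\max(1-8x,0)$ arbitrarily well in the norm $\|g\|_{2}+\|g'\|_{2}$. So in (\ref{c}) one may take $I_{1}=8$ and $I_{0}=1/24$, up to an arbitrarily small error.

For the first choice let $R=2.8$ and $Q(x)=1-1.1x$. Then $\omega(1)^{2}=e^{5.6}/100<2.705$, and
\begin{align*}
\int_{0}^{1}\omega^{2}&=\frac{1.5016\,e^{5.6}-46.1}{5.6^{3}}<2.05,\\
\int_{0}^{1}(\omega')^{2}&=\frac{31.090304\,e^{5.6}-168.2464}{5.6^{3}}<46.92 .
\end{align*}
Hence $c<20.21$, and \textbf{Lemma \ref{lev}} applies with $\kappa_{1}=-0.0737$.

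For the second choice let $R=8$ and
\[
Q(x)=\frac{1+e^{-16}}{1+y},\qquad y=e^{32x-16}.
\]
Then $Q(0)=1$ and $Q(x)+Q(1-x)$ is constant. This $Q$ is a limit of admissible polynomials in $C^{1}[0,1]$, as one sees by approximating $Q'$ by polynomials symmetric about $\hf$. Extend the integrals in (\ref{c}) to the whole real line. Apart from the factor $(1+e^{-16})^{2}$, they are then
\[
\frac{e^{8}}{32}\int_{0}^{\infty}\frac{y^{-1/2}\,dy}{(1+y)^{2}}=\frac{\pi e^{8}}{64},\qquad
2e^{8}\int_{0}^{\infty}\frac{y^{-1/2}(1-3y)^{2}\,dy}{(1+y)^{4}}=\pi e^{8}.
\]
Hence $c\leq(1+e^{-16})^{2}(1+\pi e^{8}/6)<0.524\,e^{8}$, and \textbf{Lemma \ref{lev}} applies with $\kappa_{2}=0.0807$.

Use the first inequality of \textbf{Lemma \ref{count}} with the second choice, and the second inequality with the first choice. Outside a set $\mathcal{E}\subset[T,3T]$ of measure $2\epsilon T$,
\[
\sum_{m\ \mathrm{odd}}n_{m}\geq\kappa_{2}\frac{K}{2\pi}-1,\qquad\sum_{m}(2-m)n_{m}\geq\kappa_{1}\frac{K}{2\pi}-1 .
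\]
In the sum of the left sides $n_{1}$ has coefficient $2$, and no other $n_{m}$ has a positive coefficient. For large $K$ it follows that
\[
n_{1}\geq0.0034\,\frac{K}{2\pi},\qquad\sum_{m\ \mathrm{odd}}n_{m}\geq0.0806\,\frac{K}{2\pi}.
\]

Finally, let $hL\to\infty$ with $h\leq\hf T$. The mean over $t\in[T,2T]$ of the measure of $\mathcal{E}\cap[t,t+h]$ is at most $2\epsilon h$. So this measure is at most $h/200$, except for $t$ in a set of measure $400\epsilon T$. For the remaining $t$, integrate the last two inequalities over those intervals $(u,u+K/L)\subset(t,t+h)$ with $u\notin\mathcal{E}$. Each zero is counted for a set of $u$ of measure at most $K/L$, so the two proportions are reduced by a factor no smaller than $0.995-o(1)$. Letting $\epsilon\to0$ yields the first result.

\begin{Thm}\label{t1}
Let $h=h(T)\leq\hf T$ satisfy $h\log T\to\infty$. For all $t\in[T,2T]$ outside a set of measure $o(T)$, the zeroes of $\zeta(s)$ with ordinate in $(t,t+h)$ include at least
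\[
\frac{1}{300}\cdot\frac{h\log T}{2\pi}
\]
that are simple and on the critical line. They also include at least $0.08\,h\log T/2\pi$ distinct critical zeroes of odd order.
\end{Thm}

\section{Long Gaps}\label{gaps}

Let $t_{1}<t_{2}<\cdots$ be the positive ordinates of the critical zeroes. Fujii \cite{Fujii} showed that the gaps between the ordinates of \emph{all} zeroes have moments of the expected order. On the Riemann hypothesis, therefore, $\sum_{t_{n}\leq T}(t_{n+1}-t_{n})^{k}\ll TL^{1-k}$ for every $k\geq1$; see also \cite{Ivic1995}.

Unconditionally, Selberg's mean square argument bounds by $O(T/\lambda)$ the measure of those $t$ with no critical zero within $\lambda/L$. This is enough for $k<2$ but not for $k=2$. Ivi\'c and Jutila \cite{IJ} used a fourth moment without a mollifier to count long gaps. Their work gives (see also \cite{IvicSurvey})
\begin{equation}\label{IJ}
\sum_{t_{n}\leq T}(t_{n+1}-t_{n})^{3}\ll T\log^{6}T,
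\end{equation}
which is too weak by a power of $L$ to control gaps of ordinary size. This section improves $T/\lambda$ to $T/\lambda^{2}$ (\textbf{Theorem \ref{t2}} on p.\pageref{t2}) and deduces the expected order for $k<3$ (\textbf{Theorem \ref{t3}} on p.\pageref{t3}). The shifts needed are too large for \textbf{Lemma \ref{twist}}, so the fourth moment is estimated directly.

\subsection{Detecting a gap}

Let $Y=T^{\delta}$, with $\delta>0$ small and fixed, and let $1/L\leq H\leq Y$. In this section $C$ denotes an absolute constant, independent of $\delta$, which may change from line to line.

Take a smooth $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $[0,\hf]$ and to $0$ on $[1,\infty)$. Following Selberg, put
\[
\phi(s)=\sum_{n}\frac{\beta_{n}}{n^{s}},\qquad\beta_{n}=d_{-1/2}(n)\,\chi\Big(\frac{\log n}{\log Y}\Big),\qquad J(t)=Z(t)|\phi(\hf+it)|^{2}.
\]
Then
\begin{equation}\label{J2}
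\av{J^{2}}\ll1 .
\end{equation}
To see this, apply \textbf{Lemma \ref{twist}} with $k=1$ to the coefficients of $\phi^{2}$, with shifts on the circles of radii $1/L$ and $2/L$. Insert (\ref{four}) with $\nu=100$, and use (\ref{euler}). The exponents of the zeta factors add up to $(1-\hf-\hf)^{2}=0$. Both terms are therefore $O(1)$ by (\ref{size}) and (\ref{move}), and the maximum modulus principle removes the shifts.

Choose smooth even functions $f_{0}$ and $f_{1}$ with $f_{0}(0)=f_{1}(0)=1$ and with non-negative Fourier transforms. Take $f_{0}(x)=\int w_{0}(u)e^{-iux}du$ with $w_{0}$ smooth and supported in $[-1,1]$, and take $f_{1}$ supported in $[-\hf,\hf]$. Put
\[
f(x)=f_{0}(Hx)f_{1}(x/\log Y),\qquad w(u)=\frac1{2\pi}\int f(x)e^{iux}\,dx .
\]
On $\mathbb{R}$, the function $w$ is the convolution of two probability densities. One is supported in $[-H,H]$, and the other decays rapidly on the scale $1/L$. Thus $w\geq0$ and
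\begin{equation}\label{tail}
\int_{|u|>2H}w(u)\,du\ll(HL)^{-2}.
\end{equation}
Moreover $w$ is entire, and integration by parts gives
\begin{equation}\label{w}
w(u)\ll_{j}H^{-1}Y^{|\Im u|}(1+|\Re u|/H)^{-j}\qquad(j\geq0).
\end{equation}

Let $t\asymp T$. In $\int w(u)(\zeta\phi^{2})(\hf+it+iu)\,du$, move the contour to $\Im u=-3/2$. The pole is negligible by (\ref{w}), and termwise integration multiplies the $n$th term of the Dirichlet series by $f(\log n)$. The coefficients of $\zeta\phi^{2}$ vanish for $1<n\leq\sqrt{Y}$, while $f(\log n)=0$ for $n>\sqrt{Y}$. The integral is therefore $1+o(1)$, whence
\begin{equation}\label{lower}
\int w(u)|J(t+u)|\,du\geq1-o(1).
\end{equation}

Put $P=P(t)=\sqrt{t/2\pi}$. For $|u|\leq T^{1/2}$ one has
\[
\theta(t+u)=\theta(t)+u\log P+O((1+u^{2})/T).
\]
The same change of contour now gives $\int w(u)J(t+u)\,du=e^{i\theta(t)}D(t)+o(1)$, where
\[
D(t)=\sum_{r}c_{r}\sum_{n}n^{-1/2}(nr)^{-it}f\Big(\log\frac{nr}{P}\Big),\qquad c_{r}=\sum_{a/b=r}\frac{\beta_{a}\beta_{b}}{\sqrt{ab}} .
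\]
Here $r$ runs over the positive rationals. The $c_{r}$ are real, $c_{r}=c_{1/r}$ and $\sum|c_{r}|\ll Y$. Only $PY^{-2}\leq n\leq PY^{2}$ contribute.

If $Z$ does not change sign in $(t-2H,t+2H)$, then (\ref{lower}) shows that
\begin{equation}\label{alt}
|D(t)|\geq\frac12\qquad\text{or}\qquad\int_{|u|>2H}w(u)|J(t+u)|\,du\geq\frac15 .
\end{equation}
By (\ref{J2}), (\ref{tail}) and (\ref{w}), the second alternative holds on a subset of $[T,2T]$ of measure $O(T(HL)^{-2})$. The same bound for the first alternative will follow from
\begin{equation}\label{goal}
\av{|D|^{4}}\ll(HL)^{-2}.
\end{equation}

\subsection{The off-diagonal terms}

Write $\psi_{j}(x)=f(\log(xr_{j}/P))$. The diagonal part of $|D|^{4}$ is
\[
\cD(P)=\sum_{n_{1}r_{1}n_{2}r_{2}=n_{3}r_{3}n_{4}r_{4}}\ \prod_{j=1}^{4}c_{r_{j}}n_{j}^{-1/2}\psi_{j}(n_{j}).
\]

\begin{lem}\label{off}
$\av{|D|^{4}}\leq2\av{\cD(P)}+O(T^{-1/4}Y^{C})$.
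\end{lem}

The proof is the usual reduction of a twisted mean square to Kloosterman fractions (compare \cite{BCR}), for which Weil's bound suffices here. Expand $\int\Phi(t/T)|D|^{4}dt$ and fix $r_{1},\dots,r_{4},n_{2},n_{4}$. Write
\[
\frac{r_{1}r_{2}n_{2}}{r_{3}r_{4}n_{4}}=\frac{A}{B}
\]
in lowest terms, so that $A,B\leq T^{1/2}Y^{C}$. Group the terms according to $\ell=An_{1}-Bn_{3}$. Those with $\ell=0$ give the diagonal. Apart from the factor $\prod c_{r_{j}}$, the terms with a given $\ell\neq0$ sum to
\[
\sum_{x\equiv\ell\bar A\ (\mathrm{mod}\ B)}\Omega(x),\qquad
\Omega(x)=\int\Phi\Big(\frac tT\Big)\frac{\psi_{1}(x)\psi_{2}(n_{2})\psi_{3}(y)\psi_{4}(n_{4})}{\sqrt{xyn_{2}n_{4}}}\Big(\frac{Ax}{By}\Big)^{-it}dt,
\]
where $y=(Ax-\ell)/B$.

Integration by parts in $t$ shows that the terms with $|\ell|>BT^{-1/2}Y^{C}$ are negligible. So it may be assumed that $0<|\ell|\leq Y^{C}$ and $B\geq T^{1/2}Y^{-C}$. The phase $t\log(1-\ell/Ax)$ is then $O(Y^{C})$. Hence $\Omega\ll Y^{C}$, and each differentiation in $x$ saves a factor $T^{1/2}Y^{-C}$. The same is true of differentiation in $n_{2}$, when $B$ is held fixed and $A$ is proportional to $n_{2}$. Poisson summation turns the sum over $x$ into
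\[
\frac1B\sum_{m}e^{2\pi im\ell\bar A/B}\int\Omega(x)e^{-2\pi imx/B}\,dx,
\]
in which only $|m|\leq Y^{C}$ matter.

Consider $m\neq0$. Write $r_{1}r_{2}/r_{3}r_{4}=a/b$ in lowest terms, and fix $n_{4}$ and $d=(an_{2},bn_{4})$. Then $B=bn_{4}/d$ is fixed and $d\leq Y^{C}$. As $n_{2}$ varies, $A=an_{2}/d$ runs over the multiples of $a/(a,d)$ that are prime to $B$. The weight $B^{-1}\int\Omega(x)e^{-2\pi imx/B}dx$ has size and total variation $O(Y^{C})$. By completion, Weil's bound and partial summation, the sum over $n_{2}$ is $O(T^{1/4}Y^{C})$. Summing over $n_{4}$ and the remaining variables gives $O(T^{3/4}Y^{C})$.

Now consider $m=0$. Put $z=Ax$. Replace $y$ by $z/B$ in the weights, and replace $(Ax/By)^{-it}$ by $e^{-it\ell/z}$. Each term changes by $O(Y^{C}/T)$, and there are $O(TY^{C})$ terms. The term belonging to $\ell$ becomes
\begin{equation}\label{zero}
(ABn_{2}n_{4})^{-1/2}\iint W(z,t)e^{-it\ell/z}\,dt\,\frac{dz}{z},
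\end{equation}
where
\[
W(z,t)=\Phi(t/T)\psi_{1}(z/A)\psi_{2}(n_{2})\psi_{3}(z/B)\psi_{4}(n_{4}).
\]
This too is negligible for $|\ell|>BT^{-1/2}Y^{C}$, so the restrictions on $\ell\neq0$ and on $B$ may be dropped.

Add and subtract the value of (\ref{zero}) at $\ell=0$. By Poisson summation the sum over all $\ell\in\mathbb{Z}$ is
\[
(ABn_{2}n_{4})^{-1/2}\sum_{m\geq1}\frac1m\int W(P^{2}/m,t)\,dt .
\]
Since $f$ is even,
\[
\psi_{1}\Big(\frac{P^{2}}{mA}\Big)\psi_{3}\Big(\frac{P^{2}}{mB}\Big)=f\Big(\log\frac{mB}{r_{3}P}\Big)f\Big(\log\frac{mA}{r_{1}P}\Big).
\]
The substitution $(r_{1},r_{3})\mapsto(1/r_{3},1/r_{1})$ preserves $A/B$ and $c_{r_{1}}c_{r_{3}}$. It turns the expression above into the diagonal terms with $n_{1}=mB$ and $n_{3}=mA$. The sum over all $\ell$ therefore contributes a second copy of the diagonal.

The subtracted term is the integral against $\Phi(t/T)$ of
\[
\sum\Big(\prod_{j}c_{r_{j}}\Big)\frac{\psi_{2}(n_{2})\psi_{4}(n_{4})}{\sqrt{n_{2}n_{4}}}\,(AB)^{-1/2}\,(f*f)\Big(\log\frac{r_{2}n_{2}}{r_{4}n_{4}}\Big).
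\]
This is a real quadratic form indexed by the triples $(r_{1},r_{2},n_{2})$ and $(r_{3},r_{4},n_{4})$. The function $A/B\mapsto(AB)^{-1/2}$ is positive definite on the positive rationals. Indeed it is the product over primes of the positive definite functions $p^{j}\mapsto p^{-|j|/2}$. The function $f*f$ is positive definite because its Fourier transform is a positive multiple of $w^{2}$. A product of positive definite kernels is positive definite, so the subtracted term is non-negative. Discarding it proves \textbf{Lemma \ref{off}}.

\subsection{The diagonal terms}

It remains to show that $\cD(P)\ll(HL)^{-2}$. By Mellin inversion
\begin{equation}\label{mellin}
\cD(P)=\int\!\!\int\!\!\int\!\!\int G(s_{1},s_{2},s_{3},s_{4})\prod_{j=1}^{4}w(-is_{j})P^{s_{j}}\,ds_{j}
\end{equation}
along vertical lines $\Re s_{j}>0$, where
\[
G=\sum_{n_{1}r_{1}n_{2}r_{2}=n_{3}r_{3}n_{4}r_{4}}\ \prod_{j}c_{r_{j}}r_{j}^{-s_{j}}n_{j}^{-1/2-s_{j}} .
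\]
For fixed $r_{j}$ the sum over the $n_{j}$ is an Euler product. It agrees with Ramanujan's product $\zeta(2+\sum s_{j})^{-1}\prod_{i\leq2<j}\zeta(1+s_{i}+s_{j})$ except at primes dividing the numerator or denominator of $r_{1}r_{2}/r_{3}r_{4}$. At those primes the ratio of the two factors is bounded for $|\Re s_{j}|\leq1/10$. Thus
\begin{equation}\label{G0}
G=G_{0}\prod_{i\leq2<j}\zeta(1+s_{i}+s_{j}),
\end{equation}
with $G_{0}$ holomorphic and $O(Y^{C})$ for $|\Re s_{j}|\leq1/10$.

\begin{lem}\label{Gbound}
Suppose that $|\Re s_{j}|\leq5/L$ and $|\Im s_{j}|\leq2T^{1/2}$ for all $j$, and that $|s_{i}+s_{j}|\geq1/L$ for $i\leq2<j$. Then $G\ll1$.
\end{lem}

Write $r_{j}=a_{j}/b_{j}$ as in the definition of $c_{r}$, so that the summation condition becomes
\[
n_{1}a_{1}n_{2}a_{2}b_{3}b_{4}=n_{3}a_{3}n_{4}a_{4}b_{1}b_{2}.
\]
Express the eight cut-offs by (\ref{four}) with $\nu=100$, and apply (\ref{euler}). The variable $n_{j}$ has exponent $1$ and shift $s_{j}$. The variables $a_{j}$ and $b_{j}$ have exponent $-\hf$, and shifts $s_{j}+(100+i\xi)/L$ and $-s_{j}+(100+i\xi)/L$ respectively, each with its own $\xi$.

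The resulting identity holds for $0<\Re s_{j}\leq5/L$. It continues to $|\Re s_{j}|\leq5/L$, because every fractional power of $\zeta$ is taken to the right of $1+89/L$. Put $u_{j}=\Im s_{j}$ and
\[
\gamma_{p}=\hf\left(p^{-iu_{1}}+p^{-iu_{2}}-p^{iu_{3}}-p^{iu_{4}}\right).
\]
When all the $\xi$'s vanish, the sum of $e_{i}p^{-i\Im x_{i}}$ over the six variables on the left is $\gamma_{p}$. The corresponding sum on the right is $-\overline{\gamma_{p}}$. By (\ref{size}) and (\ref{move}), the product of zeta factors therefore has modulus
\[
\exp\Big\{-\sum_{p\leq T}\frac{|\gamma_{p}|^{2}}{p}+O\Big(\sum\log(2+|\xi|)\Big)\Big\}.
\]
The sum over primes is non-negative, and the transforms of the cut-offs decrease rapidly. This proves \textbf{Lemma \ref{Gbound}}.

\medskip
In (\ref{mellin}) take $\Re s_{1}=\Re s_{2}=1/L$, $\Re s_{3}=2/L$ and $\Re s_{4}=4/L$. Move $s_{1}$ to the line $\Re s_{1}=-1/10$, crossing simple poles at $-s_{3}$ and $-s_{4}$. In each residue move $s_{2}$ in the same way. By (\ref{w}) and (\ref{G0}), the integrals on the new lines are $O(P^{-1/10}Y^{C})$.

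Four double residues remain, at $s_{1}=-s_{i}$ and $s_{2}=-s_{j}$ with $i,j\in\{3,4\}$. By (\ref{w}) they may be restricted to $|\Im s_{3}|,|\Im s_{4}|\leq T^{1/2}$. Express each double residue of $G$ as an integral over two circles of radius $1/L$. Since $|s_{3}-s_{4}|\geq2/L$, \textbf{Lemma \ref{Gbound}} applies on these circles, and the residue is $O(L^{-2})$.

The powers of $P$ are bounded. The factor $w(is_{i})w(is_{j})$ is $O(H^{-2})$, and the integral of $|w(-is_{3})w(-is_{4})|$ is $O(1)$. Altogether
\[
\cD(P)\ll(HL)^{-2}+P^{-1/10}Y^{C}.
\]
For $\delta$ small enough, this and \textbf{Lemma \ref{off}} give (\ref{goal}). So both alternatives in (\ref{alt}) hold on sets of measure $O(T(HL)^{-2})$.

Now take $H=\lambda/8L$ with $\lambda\geq8$. A gap of length at least $\lambda/L$ contains an interval of length $\lambda/2L$ consisting of $t$ that satisfy (\ref{alt}). For $\lambda<8$ the number of gaps is trivially $O(TL)$. The outcome is as follows.

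\begin{Thm}\label{t2}
There is an absolute $\delta>0$ such that, uniformly for $1\leq\lambda\leq T^{\delta}$, the set of $t\in[T,2T]$ for which $Z$ has no sign change within $\lambda/\log T$ of $t$ has measure $O(T/\lambda^{2})$. The number of gaps $(t_{n},t_{n+1})\subset[T,2T]$ of length at least $\lambda/\log T$ is
\[
O(\lambda^{-3}\,T\log T).
\]
\end{Thm}

\subsection{Moments}

Fix $1\leq k<3$, and consider the sum of the $k$th powers of the gaps in $[T,2T]$. Gaps shorter than $1/L$ contribute $O(TL^{1-k})$, since there are $O(TL)$ of them. By \textbf{Theorem \ref{t2}}, gaps between $\lambda/L$ and $2\lambda/L$ contribute $O(\lambda^{k-3}TL^{1-k})$. This may be summed over the powers of two $\lambda\leq T^{\delta}$. By (\ref{IJ}), the gaps longer than $T^{\delta}/L$ contribute $O(T^{1-\delta(3-k)}L^{8})$.

In the other direction, (\ref{IJ}) shows that every gap meeting $[T,2T]$ has length $o(T)$. The gaps inside $[T,2T]$ thus have total length asymptotic to $T$, and H\"older's inequality supplies a matching lower bound. This gives the last result.

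\begin{Thm}\label{t3}
For each fixed $k$ with $1\leq k<3$,
\[
\sum_{T\leq t_{n}<t_{n+1}\leq2T}(t_{n+1}-t_{n})^{k}\asymp T(\log T)^{1-k}.
\]
In particular the sum of the squares of these gaps has order $T/\log T$.
\end{Thm}

\section{Concluding Remarks}

The random matrix model predicts that, for each fixed $K$, a positive proportion of the intervals of length $K/L$ contain no zero at all. If so, the condition $hL\to\infty$ in \textbf{Theorem \ref{t1}} cannot be weakened. The constant $1/300$ has not been optimised. It is small because the mollifier is short, and a longer polynomial in \textbf{Lemma \ref{twist}} would increase it.

The range $k\geq3$ is not reached by \textbf{Theorem \ref{t3}}. The expected bound for every $k$ would imply $t_{n+1}-t_{n}\ll t_{n}^{\epsilon}$, which is open. By the present method a bound $\av{|D|^{6}}\ll(HL)^{-3}$ would improve $T/\lambda^{2}$ in \textbf{Theorem \ref{t2}} to $T/\lambda^{3}$, but this is a problem of sixth moment type.

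\end{document}
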